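\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage{tikz}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\newcommand{\newword}[1]{\emph{\textbf{#1}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\ch}{\operatorname{char}}
\newcommand{\ehr}{\operatorname{ehr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\Def}{\operatorname{Def}}
\newcommand{\m}{\mathsf{m}}

\begin{document}

\title{Positroids are Ehrhart positive}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
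  Positroids are the matroids that index the cells of the totally nonnegative Grassmannian. Ferroni, Jochemko and Schr\"oter conjectured that the Ehrhart polynomials of their base polytopes have positive coefficients. We prove this conjecture, and we prove it for all lattice polypositroids in the sense of Lam and Postnikov. We also show that every Ehrhart coefficient is monotone under inclusion of these polytopes. Both results come from explicit formulas that count lattice points by volumes of faces with nonnegative weights. We obtain the weights from integral operators that satisfy the same recurrence as the characters of vertex cones.
\end{abstract}

\maketitle

%
\section{Introduction}
%

The number of lattice points in the $t$th dilate of a lattice polytope $P$ is a polynomial $\ehr_P(t)$, and $P$ is \emph{Ehrhart positive} if all coefficients in degrees $0,\ldots,\dim P$ are positive. De Loera, Haws and K\"oppe \cite{DHK} conjectured this property for base polytopes of matroids, and Castillo and Liu \cite{CL18} conjectured it for all lattice generalized permutohedra. Ferroni \cite{Fer-not} disproved both conjectures. Ferroni, Jochemko and Schr\"oter \cite{FJS} then proposed that positivity survives for \emph{positroids}, the matroids arising in Postnikov's study of total positivity \cite{Pos06}.

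Their conjecture has been confirmed for uniform matroids \cite{Fer-hyp}, minimal matroids \cite{Fer-min}, matroids of rank two \cite{FJS} and panhandle matroids \cite{DMV}. Ferroni, Morales and Panova \cite{FMP} proved that order polynomials of skew shapes have nonnegative coefficients. This settled the case of snake matroids and led them to the case of all lattice path matroids \cite{FMP2}, which to our knowledge is the strongest earlier result. Apart from bounds on single coordinates, a lattice path matroid polytope is cut out by bounds on one chain of partial sums. A general positroid polytope has bounds on the sums over all cyclic intervals, and these intervals may branch and cross.

In this paper, we prove the conjecture for all positroids, and more generally for the lattice \emph{polypositroids} of Lam and Postnikov \cite{LP}. In fact, we prove that if $P\subseteq Q$ are lattice polypositroids, then each coefficient of $\ehr_P$ is at most the corresponding coefficient of $\ehr_Q$. We do so by writing the number of lattice points, and its rate of change as a facet moves outward, as nonnegative combinations of volumes of faces. Formulas of the first kind go back to McMullen \cite{McM}, with general constructions due to Pommersheim and Thomas \cite{PT} and to Berline and Vergne \cite{BV}. Castillo and Liu \cite{CL18} proposed using them to prove Ehrhart positivity, but found that nonnegative weights do not exist for permutohedra of large dimension \cite{CL21}. Our weights make essential use of the cyclic order of the coordinates.

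Our method resembles the proof by Armon, Assaf, Bowling and Ehrhard \cite{AABE} of Kohnert's rule for flagged Schur modules. They identify a manifestly positive sum with a character by checking that it obeys Magyar's recurrence \cite{Mag}. The one difficult step of that recurrence is an isobaric divided difference, which they realize positively by closing a set along root strings in a crystal. Here the character is that of a vertex cone, and the difficult step of its recurrence is again summation along a root string. The role of the crystal is played by a pair of positive operators on functions on $[0,1]$, which split a string into the contributions of its endpoint and of its interior.

The paper is organized as follows. In Section~\ref{sec:polytopes}, we review polypositroids, reduce to vertex cones indexed by noncrossing trees, and state the recurrence for their characters. In Section~\ref{sec:operators}, we construct the operators, use them to attach a nonnegative kernel to each face of a vertex cone, and show that a sum of these kernels obeys the recurrence. In Section~\ref{sec:ehrhart}, we pass from cones back to polytopes and prove our main result, Theorem~\ref{thm:main}.

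Several consequences follow. Series-parallel matroids and laminar matroids are Ehrhart positive, since they become positroids after relabeling. Among positroids of given rank and size, the uniform matroid maximizes every Ehrhart coefficient, as Ferroni \cite{Fer-min} conjectured for matroids in general. Minkowski sums of lattice deformations of the cyclohedron have multivariate Ehrhart polynomials with nonnegative coefficients. We close by noting that neither of the two conditions defining a polypositroid can be dropped.

%
\section{Polytopes and characters}
%
\label{sec:polytopes}

We begin with the polytopes in question, and then express their lattice points through the characters of a special family of unimodular cones.

\subsection{Polypositroids}

Fix $n\geq 2$ and arrange $[n]=\{1,\ldots,n\}$ around a circle. Let $\I$ be the set of cyclic intervals other than $\varnothing$ and $[n]$. It is closed under the complement $I\mapsto\bar I$. For $S\subseteq[n]$, write $e_S=\sum_{i\in S}e_i$ and $x(S)=\sum_{i\in S}x_i$. A \newword{bound vector} is a function $f:\I\cup\{[n]\}\to\R$. It determines the bounded, possibly empty, polyhedron
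\[
  P(f)=\{x\in\R^n \mid x([n])=f([n]),\ x(I)\leq f(I)\text{ for all } I\in\I\}.
\]
Polytopes of this form are called \newword{alcoved}. A \newword{generalized permutohedron} is a polytope in $\R^n$ each of whose edges is parallel to some $e_i-e_j$.

\begin{definition}[\cite{LP}]
  A \newword{polypositroid} is an alcoved generalized permutohedron.
\end{definition}

The base polytope of a matroid $M$ on $[n]$ is $P_M=\conv\{e_B\mid B\text{ a basis of }M\}$. A \newword{positroid} is the matroid of the columns of a real matrix of full row rank whose maximal minors are nonnegative.

\begin{theorem}[\cite{ARW,LP}]\label{thm:positroid}
  A matroid $M$ on $[n]$ is a positroid if and only if $P_M$ is a polypositroid.
\end{theorem}

For example, the uniform matroid $U_{2,4}$ gives the octahedron with $x([4])=2$ and $0\leq x_i\leq 1$. Its Ehrhart polynomial is $\frac23t^3+2t^2+\frac73t+1$.

\begin{conjecture}[\cite{FJS}]\label{conj:main}
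  For every positroid $M$, the polytope $P_M$ is Ehrhart positive.
\end{conjecture}

Two intervals $I,J\in\I$ \newword{cross} if the four sets $I\cap J$, $I\cap\bar J$, $\bar I\cap J$, $\bar I\cap\bar J$ are all nonempty. In that case $I\cap J$ and $I\cup J$ belong to $\I$. We call a bound vector $f$ \newword{admissible} if $P(f)\neq\varnothing$ and
\begin{equation}\label{e:submodular}
  f(I)+f(J)\geq f(I\cap J)+f(I\cup J)\quad\text{whenever $I$ and $J$ cross.}
\end{equation}
The admissible bound vectors form a convex cone.

For a polytope $P$, set $f_P(S)=\max_{x\in P}x(S)$. If $P$ is alcoved, then $P=P(f_P)$. If $P$ is a generalized permutohedron, then $f_P$ is submodular; see \cite{LP}. Thus a lattice polypositroid $P$ equals $P(f_P)$ with $f_P$ integral and admissible.

\subsection{Trees and their characters}

The following families of intervals will index faces. The trees among them are the noncrossing trees that Lam and Postnikov \cite{LP} attach to vertices of generic polypositroids.

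\begin{definition}
  A \newword{forest} is a set $\sigma\subseteq\I$ of pairwise noncrossing intervals such that $e_{[n]}$ and the vectors $e_I$ for $I\in\sigma$ are linearly independent. A \newword{tree} is a forest with $n-1$ members.
\end{definition}

Given a tree $T$ and $\xi\in\R^n$, define numbers $D_{I,T}$, which are linear in $\xi$, by
\begin{equation}\label{e:D}
  \xi\equiv\sum_{I\in T}D_{I,T}\,e_I \pmod{\R e_{[n]}} .
\end{equation}
The \newword{character} of $T$ is
\[
  \ch(T)=\prod_{I\in T}\frac{1}{1-e^{-D_{I,T}}} .
\]
To compute it recursively, we cut the circle open.

\begin{definition}
  Let $A\subseteq[n]$ be a nonempty set with a linear order. A \newword{nest} on $A$ is a set $\sigma$ of nonempty proper intervals $J$ of $A$, each with a sign $\varepsilon_J=\pm$, such that
  \begin{enumerate}
    \item any two members of $\sigma$ are nested or disjoint;
    \item each $J\in\sigma\cup\{A\}$ has a \newword{free} element, that is, an element lying in no member of $\sigma$ properly contained in $J$.
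  \end{enumerate}
  The nest is \newword{complete} if each $J\in\sigma\cup\{A\}$ has exactly one free element, which we then denote by $p(J)$.
\end{definition}

Every element of $A$ is free in exactly one set of $\sigma\cup\{A\}$. Hence $|\sigma|\leq|A|-1$, with equality exactly when $\sigma$ is complete. Any subset of a nest is a nest. For an interval $B$ of $A$, we write $\sigma|_B$ for the set of members properly contained in $B$.

For $J$ in a complete nest $T$ on $A$, let $\hat J$ be the smallest set in $T\cup\{A\}$ properly containing $J$, and put
\[
  D_J=\varepsilon_J\,(\xi_{p(J)}-\xi_{p(\hat J)}),\qquad
  \ch(T)=\prod_{J\in T}\frac{1}{1-e^{-D_J}} .
\]
These are defined whenever $\xi$ is \newword{generic}, meaning that its coordinates are distinct.

\begin{figure}[ht]
  \begin{center}
  \begin{tikzpicture}[xscale=1,yscale=0.55]
    \foreach \i in {1,...,6} \node at (\i,0) {$\i$};
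    \draw (0.7,0.4) -- (0.7,0.7) -- node[above]{$-$} (1.3,0.7) -- (1.3,0.4);
    \draw (2.7,0.4) -- (2.7,0.7) -- node[above]{$-$} (3.3,0.7) -- (3.3,0.4);
    \draw (5.7,0.4) -- (5.7,0.7) -- node[above]{$+$} (6.3,0.7) -- (6.3,0.4);
    \draw (0.55,0.4) -- (0.55,1.7) -- node[above]{$+$} (3.45,1.7) -- (3.45,0.4);
    \draw (4.55,0.4) -- (4.55,1.7) -- node[above]{$-$} (6.45,1.7) -- (6.45,0.4);
  \end{tikzpicture}
  \end{center}
  \caption{\label{fig:nest}The complete nest $\{1^-,3^-,123^+,6^+,56^-\}$ on $[6]$.}
\end{figure}

For example, the nest in Fig.~\ref{fig:nest} has $p(123)=2$, $p(56)=5$ and $p([6])=4$. Thus $D_{1}=\xi_2-\xi_1$, $D_{123}=\xi_2-\xi_4$ and $D_{56}=\xi_4-\xi_5$.

We need two ways to turn a forest into nests. In both, a member $I'$ of the forest is either kept with the sign $+$ or replaced by its complement with the sign $-$. Each interval in $\I$ carries the linear order inherited from the circle.

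\begin{lemma}\label{lem:cut}
  Let $\sigma$ be a forest.
  \begin{enumerate}
    \item Replacing the members that contain $n$ gives a nest $\sigma^\circ$ on $[n]$.
    \item Fix $I\in\sigma$. For each other $I'\in\sigma$, exactly one of $I'$ and its complement is properly contained in $I$ or in $\bar I$. These sets form a nest $\sigma^{I}$ on $I$ and a nest $\sigma^{\bar I}$ on $\bar I$.
  \end{enumerate}
  If $\sigma=T$ is a tree, then these nests are complete, and $D_{I',T}=D_J$ whenever $J$ is the member obtained from $I'$. In \textup{(2)} we also have $D_{I,T}=\xi_{p(I)}-\xi_{p(\bar I)}$. Finally, $e_{[n]}$ and the vectors $e_{I'}$ for $I'\in T$ form a basis of $\Z^n$.
\end{lemma}

\begin{proof}
  In (2), linear independence gives $I'\neq I,\bar I$. So exactly one of the four sets in the definition of crossing is empty, which proves the first claim there.

  Taking complements preserves the property of not crossing, and two noncrossing intervals whose union is not $[n]$ are nested or disjoint. The vectors $e_J$ for the new sets $J$, together with $e_{[n]}$ in (1) or with $e_I,e_{\bar I}$ in (2), remain linearly independent. Hence none of these sets is a disjoint union of others, and free elements exist. For a tree, the nests have $n-1$ members in (1) and $n-2$ members altogether in (2), so they are complete.

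  For a complete nest on $A$, telescoping gives
  \[
    \sum_{i\in A}\xi_ie_i=\xi_{p(A)}\,e_A+\sum_{J}(\xi_{p(J)}-\xi_{p(\hat J)})\,e_J .
  \]
  Apply this with $A=[n]$, or add the cases $A=I$ and $A=\bar I$. Since $e_{\bar J}\equiv-e_J$ modulo $e_{[n]}$, comparison with \eqref{e:D} gives the stated values. The case $A=[n]$ with $\xi\in\Z^n$ also shows that the $n$ vectors in the last claim span $\Z^n$.
\end{proof}

A complete nest on $A$ leaves only one element of $A$ uncovered. If $|A|>1$, it therefore has a maximal member containing the first or the last element of $A$. Peeling off this member gives the following recurrence, which is immediate from the definitions.

\begin{proposition}\label{prop:recur}
  The characters of complete nests $T$ on $A$ are determined by:
  \begin{itemize}
    \item[(C1)] if $|A|=1$, then $\ch(T)=1$;
    \item[(C2)] if $J$ is a maximal member of $T$ at one end of $A$, then $T|_J$ and $T|_{A\setminus J}$ are complete nests on $J$ and $A\setminus J$, the latter with $p(A\setminus J)=p(A)$, and
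    \[
      \ch(T)=\frac{1}{1-e^{-D_J}}\,\ch(T|_J)\,\ch(T|_{A\setminus J}).
    \]
  \end{itemize}
\end{proposition}

Write $q_i=e^{\xi_i}$. The new factor in (C2) has the form $1/(1-q_i/q_j)$, the character of a half-infinite string in the direction of the root $e_i-e_j$. Such factors are also the two coefficients of the isobaric divided difference
\[
  F(q_i,q_j)\ \longmapsto\ \frac{F(q_i,q_j)}{1-q_j/q_i}+\frac{F(q_j,q_i)}{1-q_i/q_j}
\]
that drives the recurrence in \cite{Mag,AABE}.

\subsection{Noncrossing fans}

For a tree $T$, let $v_T(f)$ be the solution of $x([n])=f([n])$ and $x(I)=f(I)$ for $I\in T$. It is linear in $f$, and it is a lattice point when $f$ is integral, by Lemma~\ref{lem:cut}.

\begin{definition}
  A nonempty set $\T$ of trees is a \newword{noncrossing fan} if, for some bound vector $f^0$, the members of $\T$ are exactly the sets $\{I\in\I\mid v(I)=f^0(I)\}$ for $v$ a vertex of $P(f^0)$. Its \newword{faces} are the subsets of its trees, and its \newword{deformation cone} is
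  \[
    \Def(\T)=\{f\mid v_T(f)\in P(f)\text{ for all }T\in\T\}.
  \]
\end{definition}

Thus $\T$ records the normal fan of the simple polytope $P(f^0)$. There are finitely many noncrossing fans, and each $\Def(\T)$ is a closed rational polyhedral cone.

\begin{lemma}\label{lem:cover}
  Every admissible bound vector lies in $\Def(\T)$ for some noncrossing fan $\T$.
\end{lemma}

\begin{proof}
  Let $f$ be admissible and put $h(S)=|S|(n-|S|)$. Then $h>0$ on $\I$ and $h([n])=0$, while for crossing $I,J$ we have
  \[
    h(I)+h(J)-h(I\cap J)-h(I\cup J)=2\,|I\setminus J|\,|J\setminus I|>0 .
  \]
  So for $\epsilon>0$, every $g$ sufficiently near $f+\epsilon h$ has $P(g)\neq\varnothing$ and satisfies \eqref{e:submodular} strictly. If $g$ also avoids finitely many hyperplanes, then at each vertex $v$ of $P(g)$ exactly $n-1$ inequalities are tight, and their normals are linearly independent together with $e_{[n]}$. If two tight intervals $I,J$ crossed, then
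  \[
    g(I)+g(J)=v(I\cap J)+v(I\cup J)\leq g(I\cap J)+g(I\cup J),
  \]
  contrary to strictness. Hence $g$ determines a noncrossing fan.

  Choose a sequence of such $g$ converging to $f$. After passing to a subsequence, the fan $\T$ is constant. Since $\Def(\T)$ is closed, it contains $f$.
\end{proof}

For a face $\sigma$ of $\T$ and $f\in\Def(\T)$, set
\[
  F_\sigma(f)=\conv\{v_T(f)\mid \sigma\subseteq T\in\T\}.
\]
This polytope varies continuously with $f$. It lies in a translate of the space $L_\sigma$ defined by $x([n])=0$ and $x(I)=0$ for $I\in\sigma$, which has dimension $n-1-|\sigma|$. Integrals over $F_\sigma(f)$, and its volume $\vol F_\sigma(f)$, are taken with respect to the Lebesgue measure on this translate for which $L_\sigma\cap\Z^n$ has covolume $1$. They are continuous in $f$, and they vanish when $F_\sigma(f)$ has smaller dimension than $L_\sigma$.

Brion's theorem \cite{Bri} says that the sum of $e^{\langle\xi,x\rangle}$ over the lattice points of a rational polytope is the sum of the corresponding meromorphic functions for the tangent cones at its vertices. The same is true for the integral over any polytope. These functions extend to valuations that vanish on polyhedra containing a line; see \cite{Bar}. We use the theorem in the following form.

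\begin{proposition}\label{prop:brion}
  Let $\T$ be a noncrossing fan, $f\in\Def(\T)$, and $\xi$ generic. If $f$ is integral, then $P(f)$ is a lattice polytope and
  \begin{equation}\label{e:brion-sum}
    \sum_{x\in P(f)\cap\Z^n}e^{\langle\xi,x\rangle}=\sum_{T\in\T}e^{\langle\xi,v_T(f)\rangle}\ch(T).
  \end{equation}
  For every face $\sigma$ of $\T$, whether or not $f$ is integral,
  \begin{equation}\label{e:brion-int}
    \int_{F_\sigma(f)}e^{\langle\xi,x\rangle}\,dx=\sum_{\sigma\subseteq T\in\T}e^{\langle\xi,v_T(f)\rangle}\prod_{I\in T\setminus\sigma}\frac1{D_{I,T}} .
  \end{equation}
\end{proposition}

\begin{proof}
  Let $C_T$ be the cone spanned by $\pm e_{[n]}$ and the $e_I$ for $I\in T$. These are the maximal cones of a complete fan, and $v_T(f)$ maximizes each functional in $C_T$ over $P(f)$. So the vertices of $P(f)$ are the points $v_T(f)$, and the normal cone at a vertex $v$ is subdivided by the $C_T$ with $v_T(f)=v$. By polarity, modulo polyhedra containing a line, the tangent cone at $v$ is the sum over these $T$ of the cones
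  \[
    \{x\mid x([n])=f([n]),\ x(I)\leq f(I)\text{ for }I\in T\}.
  \]
  By Lemma~\ref{lem:cut}, the slacks $f(I)-x(I)$ are lattice coordinates on such a cone. By \eqref{e:D}, on this cone
  \[
    \langle\xi,x\rangle=\langle\xi,v_T(f)\rangle-\sum_{I\in T}D_{I,T}\,(f(I)-x(I)).
  \]
  Summing geometric series gives \eqref{e:brion-sum}.

  For $\epsilon>0$, the polytope $P(f+\epsilon f^0)$ is simple with fan $\T$, and $F_\sigma(f+\epsilon f^0)$ is one of its faces. Integrating over the tangent cones of this face gives \eqref{e:brion-int} for $f+\epsilon f^0$. Now let $\epsilon\to0$.
\end{proof}

Comparing \eqref{e:brion-sum} with \eqref{e:brion-int} shows what is needed. We must expand $\ch(T)$ in the products $\prod_{I\in T\setminus\sigma}D_{I,T}^{-1}$, with coefficients that are nonnegative and depend on $\sigma$ but not on $T$.

%
\section{String operators}
%
\label{sec:operators}

To find such an expansion, we replace the factor in (C2) by an operator that has this factor as an eigenvalue.

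\subsection{Divided differences as integrals}

Our operators act on continuous functions on $[0,1]$. We identify a continuous function $m(s)$ with multiplication by $m$. We identify a continuous \newword{kernel} $N(s,s')$ with the operator $u\mapsto\int_0^1N(s,s')u(s')\,ds'$. A product of such operators with at least one kernel among its factors is again a kernel, and it is pointwise nonnegative if all its factors are.

For $i\in[n]$, define
\[
  u_i(s)=\frac{1}{s+(1-s)q_i},\qquad K_i(s,s')=q_i\,u_i(s)\,u_i(s').
\]
These are positive and jointly continuous in $s,s'\in[0,1]$ and $\xi\in\R^n$, and they equal $1$ at $\xi=0$. Since $u_i(0)=1/q_i$ and $u_i(1)=1$, we have
\begin{equation}\label{e:ends}
  K_i(0,s)=u_i(s),\qquad K_i(1,s)=q_iu_i(s),\qquad K_i(0,1)=1 .
\end{equation}
The derivative of $\log(u_i/u_j)$ in $s$ is $(q_i-q_j)u_iu_j$. This gives the classical integral for the divided difference of the logarithm,
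\begin{equation}\label{e:log}
  \int_0^1u_i(s)u_j(s)\,ds=\frac{\xi_i-\xi_j}{q_i-q_j}\qquad(\xi_i\neq\xi_j).
\end{equation}

\begin{definition}
  The \newword{endpoint functions} of a kernel $N$ are
  \[
    \m^-(N)(s)=s\,N(0,s),\qquad \m^+(N)(s)=(1-s)\,N(1,s).
  \]
\end{definition}

Both depend linearly on $N$, and both are nonnegative when $N$ is. The next lemma splits the character of a root string into a term for its endpoint and a term for its interior. The factor $1/D$ in the latter is the integral of $e^{-Dy}$ over $y\geq0$.

\begin{lemma}\label{lem:string}
  Let $\xi_i\neq\xi_j$, $\varepsilon=\pm$ and $D=\varepsilon(\xi_i-\xi_j)$. The \newword{string operator}
  \[
    S=\m^\varepsilon(K_i)+\frac1D\,K_i
  \]
  satisfies
  \[
    SK_j=K_jS=\frac{1}{1-e^{-D}}\,K_j .
  \]
\end{lemma}

\begin{proof}
  The operator $S$ is symmetric for the pairing $\int_0^1 uu'\,ds$, and $K_j(s,s')=q_ju_j(s)u_j(s')$. So it suffices to show that $u_j$ is an eigenfunction of $S$ with the stated eigenvalue.

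  Suppose $\varepsilon=-$. By \eqref{e:ends} we have $\m^-(K_i)=su_i$, and by \eqref{e:log} we have $D^{-1}K_iu_j=q_iu_i/(q_j-q_i)$. Therefore
  \[
    Su_j=u_iu_j\left(s+\frac{q_i\,(s+(1-s)q_j)}{q_j-q_i}\right)
        =u_iu_j\,\frac{q_j\,(s+(1-s)q_i)}{q_j-q_i}
        =\frac{u_j}{1-q_i/q_j},
  \]
  and $q_i/q_j=e^{-D}$.

  For $\varepsilon=+$, note that $\m^+(K_i)=(1-s)q_iu_i=1-\m^-(K_i)$. Hence $S$ is the identity minus the previous operator, and its eigenvalue on $u_j$ is $1-1/(1-q_i/q_j)=1/(1-q_j/q_i)$, as required.
\end{proof}

\subsection{Kernels of nests}

The \newword{blocks} of a nest $\sigma$ on $A$ are the free elements of $A$ and the maximal members of $\sigma$. They partition $A$ into intervals, so they are linearly ordered.

\begin{definition}\label{def:kernel}
  The \newword{kernel of a nest} $\sigma$ on $A$, denoted by $N_{A,\sigma}$, is defined recursively as the product, taken over the blocks from left to right, of
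  \begin{itemize}
    \item the kernel $K_i$, for each free element $i$ of $A$;
    \item the function $\m^{\varepsilon_J}(N_{J,\sigma|_J})$, for each maximal member $J$ of $\sigma$.
  \end{itemize}
\end{definition}

Since $A$ has a free element, this product is a kernel. Induction on $|A|$ gives the following.

\begin{lemma}\label{lem:nonneg}
  The function $N_{A,\sigma}(s,s')$ is nonnegative and jointly continuous in $s,s'\in[0,1]$ and $\xi\in\R^n$.
\end{lemma}

For example, take $\xi=0$ and the subnest $\sigma=\{3^-,123^+,6^+\}$ of the nest in Fig.~\ref{fig:nest}. The members $3^-$ and $6^+$ give the functions $s$ and $1-s$. The interval $123$ has blocks $1$, $2$, $3^-$, so its kernel is $s'$, and $123^+$ gives the function $(1-s)s$. The blocks of $[6]$ are $123^+$, $4$, $5$, $6^+$, and so $N_{[6],\sigma}(s,s')=s(1-s)(1-s')$.

In general, at $\xi=0$ each endpoint function is a nonnegative multiple of some $s^a(1-s)^b$. Each run of blocks between two consecutive free elements then contributes a multiple of a Beta integral $a!\,b!/(a+b+1)!$. Such numbers also occur as linear coefficients of the order polynomials studied in \cite{FMP}.

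\subsection{Recurrence for kernels}

For a complete nest $T$ on $A$ and generic $\xi$, form the kernel
\[
  \Phi_{A,T}=\sum_{\sigma\subseteq T}N_{A,\sigma}\prod_{J\in T\setminus\sigma}\frac1{D_J}.
\]
We now show that it obeys an operator form of the recurrence in Proposition~\ref{prop:recur}.

\begin{theorem}\label{thm:kernel}
  The kernels $\Phi_{A,T}$ satisfy:
  \begin{itemize}
    \item[(K1)] if $A=\{i\}$, then $\Phi_{A,T}=K_i$;
    \item[(K2)] if $J$ is a maximal member of $T$ at the left end of $A$, then
    \[
      \Phi_{A,T}=\Bigl(\m^{\varepsilon_J}(\Phi_{J,T|_J})+\frac1{D_J}\,\Phi_{J,T|_J}\Bigr)\,\Phi_{A\setminus J,\,T|_{A\setminus J}},
    \]
    and if $J$ is at the right end, the same holds with the two factors exchanged.
  \end{itemize}
  Consequently, $\Phi_{A,T}=\ch(T)\,K_{p(A)}$ for every complete nest $T$ on $A$.
\end{theorem}

\begin{proof}
  Statement (K1) is the definition. For (K2), suppose $J$ is at the left end; the other case is the same. A subset $\sigma\subseteq T$ consists of a subset $\sigma_1\subseteq T|_J$, a subset $\sigma_2\subseteq T|_{A\setminus J}$, and possibly $J$ itself. If $J\in\sigma$, then the blocks of $\sigma$ are $J$ followed by the blocks of $\sigma_2$, so
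  \[
    N_{A,\sigma}=\m^{\varepsilon_J}(N_{J,\sigma_1})\,N_{A\setminus J,\sigma_2}.
  \]
  If $J\notin\sigma$, then the blocks of $\sigma$ are those of $\sigma_1$ followed by those of $\sigma_2$, so
  \[
    N_{A,\sigma}=N_{J,\sigma_1}\,N_{A\setminus J,\sigma_2},
  \]
  and this term of $\Phi_{A,T}$ carries the extra factor $1/D_J$. For each member $J'\neq J$, the number $D_{J'}$ is the same in $T$ as in the smaller nest containing $J'$. Summing over $\sigma_1$ and $\sigma_2$ and using the linearity of $\m^{\pm}$ gives (K2).

  We prove the last claim by induction on $|A|$, starting from (K1) and (C1). Put $i=p(J)$ and $j=p(A)=p(A\setminus J)$, so that $D_J=\varepsilon_J(\xi_i-\xi_j)$. By induction, the factor in parentheses in (K2) is $\ch(T|_J)$ times the string operator of Lemma~\ref{lem:string}, and the other factor is $\ch(T|_{A\setminus J})K_j$. By that lemma, their product in either order is
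  \[
    \frac{1}{1-e^{-D_J}}\,\ch(T|_J)\,\ch(T|_{A\setminus J})\,K_j .
  \]
  This equals $\ch(T)K_{p(A)}$ by (C2).
\end{proof}

%
\section{Ehrhart coefficients}
%
\label{sec:ehrhart}

We extract two families of weights from the kernels. The first counts lattice points, and the second measures how the count changes when a facet moves.

\subsection{Weights on faces}

We use the nests supplied by Lemma~\ref{lem:cut}.

\begin{definition}
  For a forest $\sigma$ and a member $I\in\sigma$, set
  \[
    a_\sigma(\xi)=N_{[n],\sigma^\circ}(0,1),\qquad
    b_{\sigma,I}(\xi)=\int_0^1N_{I,\sigma^I}(1,s)\,N_{\bar I,\sigma^{\bar I}}(0,s)\,ds .
  \]
  The \newword{weights} of $\sigma$ are $\alpha_\sigma=a_\sigma(0)$ and $\beta_{\sigma,I}=b_{\sigma,I}(0)$.
\end{definition}

By Lemma~\ref{lem:nonneg}, the functions $a_\sigma$ and $b_{\sigma,I}$ are continuous and nonnegative. Their definition does not refer to any tree containing $\sigma$.

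\begin{lemma}\label{lem:local}
  For a tree $T$, a member $I\in T$ and generic $\xi$, we have
  \begin{align}
    \ch(T)&=\sum_{\sigma\subseteq T}a_\sigma(\xi)\prod_{I'\in T\setminus\sigma}\frac1{D_{I',T}},\label{e:local-a}\\
    D_{I,T}\,\ch(T)&=\sum_{I\in\sigma\subseteq T}b_{\sigma,I}(\xi)\prod_{I'\in T\setminus\sigma}\frac1{D_{I',T}}.\label{e:local-b}
  \end{align}
\end{lemma}

\begin{proof}
  For \eqref{e:local-a}, apply Theorem~\ref{thm:kernel} to $T^\circ$ and evaluate at $(s,s')=(0,1)$, using \eqref{e:ends} and Lemma~\ref{lem:cut}.

  For \eqref{e:local-b}, the map $\sigma\mapsto(\sigma^I,\sigma^{\bar I})$ is a bijection from the subsets of $T$ containing $I$ to the pairs consisting of a subset of $T^I$ and a subset of $T^{\bar I}$. Let $i=p(I)$ and $j=p(\bar I)$ be the free elements in these two complete nests. By Lemma~\ref{lem:cut}, Theorem~\ref{thm:kernel} and \eqref{e:ends}, the right side of \eqref{e:local-b} equals
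  \[
    \int_0^1\Phi_{I,T^I}(1,s)\,\Phi_{\bar I,T^{\bar I}}(0,s)\,ds
    =\ch(T^I)\,\ch(T^{\bar I})\int_0^1q_i\,u_i(s)u_j(s)\,ds .
  \]
  Since $D_{I,T}=\xi_i-\xi_j$, the last integral is $D_{I,T}/(1-e^{-D_{I,T}})$ by \eqref{e:log}. The product is therefore $D_{I,T}\ch(T)$.
\end{proof}

\begin{theorem}\label{thm:formula}
  For a noncrossing fan $\T$ and an integral $f\in\Def(\T)$, we have
  \begin{equation}\label{e:formula}
    \ehr_{P(f)}(t)=\sum_{\sigma}\alpha_\sigma\,\vol F_\sigma(f)\;t^{\,n-1-|\sigma|},
  \end{equation}
  where $\sigma$ runs over the faces of $\T$. In particular, all coefficients are nonnegative.
\end{theorem}

\begin{proof}
  Substitute \eqref{e:local-a} into \eqref{e:brion-sum}, exchange the sums over $T$ and $\sigma$, and apply \eqref{e:brion-int}. For generic $\xi$, this gives
  \[
    \sum_{x\in P(f)\cap\Z^n}e^{\langle\xi,x\rangle}=\sum_\sigma a_\sigma(\xi)\int_{F_\sigma(f)}e^{\langle\xi,x\rangle}\,dx .
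  \]
  Both sides are continuous in $\xi$, so the identity holds at $\xi=0$. Now replace $f$ by $tf$ for a positive integer $t$, and use $P(tf)=tP(f)$ and $F_\sigma(tf)=tF_\sigma(f)$.
\end{proof}

For example, consider the linear coefficient for the octahedron $P_{U_{2,4}}$. Each of its twelve edges has volume $1$ and is given by $x_i=1$, $x_j=0$ for some $i\neq j$, with no other inequality tight along the edge. The edges of nonzero weight are as follows.
\[
  \begin{array}{c|ccccc}
    (i,j) & (1,3) & (2,3) & (3,2) & (2,4) & (3,4)\\ \hline
    \sigma^\circ & \{1^+,3^-\} & \{2^+,3^-\} & \{2^-,3^+\} & \{2^+,123^+\} & \{3^+,123^+\}\\
    \alpha_\sigma & 1/2 & 1/6 & 1/6 & 1/2 & 1
  \end{array}
\]
The weights add up to $7/3$, in agreement with the polynomial given earlier.

The formula also applies to Minkowski sums within one deformation cone.

\begin{corollary}\label{cor:mixed}
  Let $f_1,\ldots,f_r\in\Def(\T)$ be integral. For nonnegative integers $t_1,\ldots,t_r$, the number of lattice points in $t_1P(f_1)+\cdots+t_rP(f_r)$ is a polynomial in $t_1,\ldots,t_r$ with nonnegative coefficients.
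\end{corollary}

\begin{proof}
  Fix a face $\sigma$ and a functional $c$. Choose $T\supseteq\sigma$ so that $v_T(f^0)$ maximizes $c$ on $F_\sigma(f^0)$. In the basis consisting of $e_{[n]}$ and the $e_I$ for $I\in T$, the coefficients of $c$ indexed by $T\setminus\sigma$ are nonnegative. Hence $v_T(f)$ maximizes $c$ on $F_\sigma(f)$ for every $f\in\Def(\T)$. So the support function of $F_\sigma(f)$ is linear in $f$, and $F_\sigma(\sum t_kf_k)=\sum t_kF_\sigma(f_k)$. This includes $F_\varnothing(f)=P(f)$. The claim now follows from \eqref{e:formula} at $t=1$ and the nonnegativity of mixed volumes.
\end{proof}

The cyclohedron is a simple polytope whose facets are indexed by $\I$ and meet only when the intervals do not cross \cite{Pos09}. Its normal fan is thus a noncrossing fan, and Corollary~\ref{cor:mixed} applies to all of its lattice deformations.

\subsection{Moving the facets}

Write $g\preceq g'$ for polynomials $g,g'$ when $g'-g$ has nonnegative coefficients. We first compare two polytopes in the same deformation cone.

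\begin{lemma}\label{lem:move}
  Let $f,f'\in\Def(\T)$ be integral with $f([n])=f'([n])$, and put $f_\theta=(1-\theta)f+\theta f'$. Then
  \[
    \ehr_{P(f')}(t)-\ehr_{P(f)}(t)=\sum_\sigma t^{\,n-|\sigma|}\sum_{I\in\sigma}(f'(I)-f(I))\,\beta_{\sigma,I}\int_0^1\vol F_\sigma(f_\theta)\,d\theta .
  \]
  In particular, if $f\leq f'$, then $\ehr_{P(f)}\preceq\ehr_{P(f')}$.
\end{lemma}

\begin{proof}
  Fix a generic $\xi$, and let $Z(\theta)$ be the right side of \eqref{e:brion-sum} with $f_\theta$ in place of $f$. By \eqref{e:D},
  \[
    \frac{d}{d\theta}\langle\xi,v_T(f_\theta)\rangle=\sum_{I\in T}D_{I,T}\,(f'(I)-f(I)).
  \]
  Since $\Def(\T)$ is convex, it contains each $f_\theta$ with $0\leq\theta\leq1$. So \eqref{e:local-b} and \eqref{e:brion-int} give
  \[
    Z'(\theta)=\sum_\sigma\sum_{I\in\sigma}(f'(I)-f(I))\,b_{\sigma,I}(\xi)\int_{F_\sigma(f_\theta)}e^{\langle\xi,x\rangle}\,dx .
  \]
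  Integrate over $0\leq\theta\leq1$. By \eqref{e:brion-sum}, the left side becomes the difference between the sums of $e^{\langle\xi,x\rangle}$ over the lattice points of $P(f')$ and of $P(f)$. Both sides are now continuous in $\xi$, and setting $\xi=0$ proves the identity at $t=1$. Applying it to $tf$ and $tf'$ proves it for every positive integer $t$.
\end{proof}

\subsection{Positivity for positroids}

Joining the deformation cones together gives our main result.

\begin{theorem}\label{thm:main}
  Let $P$ and $Q$ be lattice polypositroids in $\R^n$.
  \begin{enumerate}
    \item If $P\subseteq Q$, then $\ehr_P\preceq\ehr_Q$.
    \item The polytope $P$ is Ehrhart positive.
  \end{enumerate}
\end{theorem}

\begin{proof}
  For (1), the bound vectors $f_P\leq f_Q$ are integral and admissible, and they agree on $[n]$. Every point of the segment joining them is admissible. By Lemma~\ref{lem:cover}, the segment is covered by finitely many cones $\Def(\T)$, each of which meets it in a closed subsegment with rational endpoints, or not at all. So there are rational points
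  \[
    f_P=f_0\leq f_1\leq\cdots\leq f_r=f_Q
  \]
  on the segment such that any two consecutive ones lie in a common deformation cone. Choose a positive integer $c$ making every $cf_k$ integral. Applying Lemma~\ref{lem:move} to consecutive pairs gives $\ehr_{cP}\preceq\ehr_{cQ}$. Since $\ehr_{cP}(t)=\ehr_P(ct)$, and likewise for $Q$, this proves (1).

  For (2), the edges of $P$ are parallel to roots. So there is a set partition $B_1,\ldots,B_k$ of $[n]$ such that the affine hull of $P$ is parallel to the space where $x(B_1)=\cdots=x(B_k)=0$, and $\dim P=n-k$. Dilating a rational point of the relative interior of $P$, we find a positive integer $c$ and a lattice point $z$ such that $cP$ contains
  \[
    R=z+\sum_{l=1}^k\conv\{e_i-e_{\min B_l}\mid i\in B_l\}.
  \]
  This product of simplices is a lattice generalized permutohedron. It is cut out of the affine hull of $cP$ by lower bounds on the coordinates, which are upper bounds on the sums over complements of single elements. The affine hull is itself cut out by the defining inequalities of $cP$ that hold with equality throughout $cP$, and each equation for $x(I)$ amounts to upper bounds on $x(I)$ and $x(\bar I)$. Hence $R$ is a polypositroid. By (1),
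  \[
    \ehr_P(ct)\succeq\ehr_R(t)=\prod_{l=1}^k\binom{t+|B_l|-1}{|B_l|-1},
  \]
  and the right side has positive coefficients in all degrees from $0$ to $n-k$.
\end{proof}

By Theorem~\ref{thm:positroid}, this settles Conjecture~\ref{conj:main}.

\begin{corollary}
  Every positroid is Ehrhart positive. If $M$ and $M'$ are positroids on $[n]$ and every basis of $M$ is a basis of $M'$, then $\ehr_{P_M}\preceq\ehr_{P_{M'}}$. In particular, if $M$ has rank $k$, then $\ehr_{P_M}\preceq\ehr_{P_{U_{k,n}}}$.
\end{corollary}

Finally, Theorem~\ref{thm:main} needs both halves of the definition of a polypositroid. Ferroni's matroids \cite{Fer-not} give lattice generalized permutohedra with negative Ehrhart coefficients. For alcoved polytopes, an order polytope due to Stanley (see \cite{LT}) does the same. Take $n=22$, put $y_j=x_1+\cdots+x_j$, and impose $y_{22}=0$ and $0\leq y_j\leq y_{21}\leq1$ for $j\leq20$. This lattice polytope is alcoved, and its Ehrhart polynomial is $\sum_{i=1}^{t+1}i^{20}$. The linear coefficient is $20$ plus the twentieth Bernoulli number, that is, $20-\frac{174611}{330}<0$.

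\end{document}
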